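\documentclass[12pt,a4paper,reqno]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{a4wide}
\usepackage[colorlinks, citecolor=blue, linkcolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[teo]{Remark}
\numberwithin{equation}{section}

\def\kn{\mathbin{\bigcirc\mkern-15mu\wedge}}
\def\SS{{\mathbb S}}
\def\RR{{\mathbb R}}
\def\eps{\varepsilon}

\title[A sharp sphere theorem for scalar curvature pinching]{A sharp sphere theorem for scalar curvature\\ pinching in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for $n$ large, a closed $n$-manifold with $|Sec|\leq 1$ and scalar curvature $R>(n-1)(n-2)$ is diffeomorphic to a spherical space form. The constant is optimal, and the lower bound on $Sec$ can be relaxed to $-\eps n$. For simply connected manifolds we show that the optimal constant is $n^{2}-5n+o(n)$.
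\end{abstract}

\maketitle

\centerline{\bf AMS subject classification: 53C20, 53C24, 53E20}

\section{Introduction}

This paper is about manifolds whose scalar curvature is close to the largest value allowed by an upper bound on the sectional curvature. Let $(M^{n},g)$ be a closed connected Riemannian manifold of dimension $n\geq4$. We write $Sec$ and $R$ for its sectional and scalar curvature, and $\mu_{1}\leq\dots\leq\mu_{n}$ for the eigenvalues of its Ricci tensor. If $Sec\leq1$, the \emph{deficit}
$$
\tau=n(n-1)-R
$$
is non-negative, and it vanishes identically only on quotients of the unit sphere.

S.-T. Yau \cite[Problem 12]{yau} proposed looking for sphere theorems in which the scalar curvature takes the place of one of the two sectional curvature bounds. He kept the lower bound. Keeping the upper one, J.-R. Gu and H.-W. Xu \cite{guxu} proved that $M$ is diffeomorphic to a spherical space form if $\tau<12/5$. Q. Cui and L. Sun \cite{cuisun} refined this result and obtained positive isotropic curvature for $\tau<6$. In these works the upper bound may depend on the point. The hypotheses are shown, by algebra, to imply the curvature conditions of M. Micallef and J. D. Moore \cite{micmoo} or of S. Brendle and R. Schoen \cite{bs,brebook}. This method cannot handle deficits which grow with $n$ (see Remark \ref{r-pic}).

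Gu and Xu conjectured that $R>\frac35n(n-1)\max Sec$ should be enough. X. Li, E. Matinpour and P. Petersen \cite{lmp} recently observed that the conjecture fails for $n\geq6$, since $\SS^{n-1}\times\SS^{1}$ has $R=(n-1)(n-2)$. They also proved that, for $n\geq5$, the pointwise condition $R>(n-1)(n-2)\max Sec$ makes the universal cover a rational homology sphere. This leaves the following question: \emph{what is the optimal constant in the sphere theorem of Gu and Xu? Is it the one given by the cylinder?}

We answer this question in high dimensions, for globally bounded sectional curvature.

\begin{teo}\label{t-main}
There is an absolute constant $\eps>0$ with the following property. Let $(M^{n},g)$ be a closed manifold of dimension $n\geq1/\eps$ with
$$
-\eps n\leq Sec\leq1\qquad\text{and}\qquad R\geq(n-1)(n-2)\,.
$$
Then either $M$ is diffeomorphic to a spherical space form, or its universal cover is isometric to the unit cylinder $\SS^{n-1}\times\RR$.
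\end{teo}

The theorem applies in particular when $|Sec|\leq1$. We can also go past the cylinder. Call $M$ \emph{standard} if it is diffeomorphic to a finite connected sum of spherical space forms and compact isometric quotients of $\SS^{n-1}\times\RR$. A standard manifold with finite fundamental group is diffeomorphic to a spherical space form, because its fundamental group is the free product of those of the summands.

\begin{teo}\label{t-sum}
For every $\delta\in(0,1]$ there is $\eps>0$ such that every closed manifold $(M^{n},g)$ of dimension $n\geq1/\eps$ with
$$
-\eps n\leq Sec\leq1\qquad\text{and}\qquad R\geq n^{2}-(5-\delta)n
$$
is standard. If $M$ is also simply connected, it is diffeomorphic to $\SS^{n}$.
\end{teo}

The number $5$ is optimal, since $\SS^{2}\times\SS^{n-2}$ has $R=n^{2}-5n+8$. More generally, on $\SS^{m}\times\SS^{n-m}$ with $2\leq m=o(n)$ the ratio $R/(n(n-1))$ tends to one. These products have $\mu_{1}+\mu_{2}=o(n)$. Once this behaviour is excluded, there is a pinching constant independent of the dimension, as Gu and Xu expected.

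\begin{teo}\label{t-free}
For every $\delta\in(0,1]$ there is $\eps>0$ such that every closed manifold $(M^{n},g)$, $n\geq4$, with
$$
|Sec|\leq1\,,\qquad R\geq(1-\eps)\,n(n-1)\qquad\text{and}\qquad\mu_{1}+\mu_{2}\geq\delta n
$$
is standard.
\end{teo}

Our starting point is an idea used by G. Catino \cite[Proposition 2.1]{cat} for Ricci solitons. One shifts the curvature tensor by a tensor of constant curvature so that all sectional curvatures have a sign, and then estimates the action on a symmetric two-tensor through the curvatures of its eigenplanes. The same shift is used in \cite{lmp} for differential forms. Here it shows that the terms which could make the Weyl tensor grow along the Ricci flow are negligible during almost the whole lifetime of the unit sphere. In that time the flow \emph{creates} positive isotropic curvature, and the classification of Brendle \cite{bre} and H. Huang \cite{huang} applies.

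We do not treat pointwise pinching, and Theorems \ref{t-main} and \ref{t-sum} say nothing in low dimensions. We also do not know whether the hypothesis $Sec\geq-\eps n$ can be dropped from Theorem \ref{t-main}. The other hypotheses imply only $Sec\geq-(n-2)$.

\section{Estimates on manifolds with bounded sectional curvature}

We work in orthonormal frames and sum over repeated indices. For an algebraic curvature tensor $X$ on $\RR^{n}$, the sectional curvature of an orthonormal pair $v,w$ is $X(v,w,v,w)$. The norm $|\cdot|$ of a tensor is the square root of the sum of the squares of all its components, and $\|\cdot\|$ is the operator norm of a matrix. For symmetric $A,B$ we set
$$
(A\kn B)_{ijkl}=A_{ik}B_{jl}+A_{jl}B_{ik}-A_{il}B_{jk}-A_{jk}B_{il}\,,\qquad I=\tfrac12\,g\kn g\,.
$$
The letter $C$ denotes \emph{absolute} constants, which may change from line to line. In particular $C$ never depends on $n$.

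A curvature tensor $X$ acts on $n\times n$ matrices by
$$
\Phi_{X}(h)_{ik}=X_{ijkl}h_{jl}\,.
$$
This operator is self-adjoint and preserves both the symmetric and the skew-symmetric matrices. By the first Bianchi identity,
\begin{equation}\label{e-skew}
\text{the skew-symmetric part of }\Phi_{X}(v\otimes w)\text{ is }\tfrac12X(\cdot,\cdot,v,w)\,.
\end{equation}
Put $X_{v}=X(v,\cdot,\cdot,\cdot)$ and define
\begin{align*}
a(X)&=\max\big\{\lambda_{\max}(\Phi_{X}),\ \max_{v}|X_{v}|\big\}\,,\\
b(X)&=\max_{v,w}|\Phi_{X}(v\otimes w)|\,,\qquad c(X)=\max_{x,y,v,w}|X(x,y,v,w)|\,,
\end{align*}
where all the vectors have unit length. These functions are subadditive, and $c(X)\leq b(X)\leq a(X)\leq|X|$. Note that $a$ involves only the \emph{largest} eigenvalue of $\Phi_{X}$. Directly from the definitions,
\begin{equation}\label{e-kn}
\begin{gathered}
a(A\kn B)\leq4|A||B|\,,\qquad c(A\kn B)\leq4\|A\|\|B\|\,,\\
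b(A\kn B)\leq2\big(|A|\,\|B\|+\|A\|\,|B|\big)\,.
\end{gathered}
\end{equation}

The following estimates will be applied to the shifted tensor $I-Rm$.

\begin{prop}\label{p-est}
Let $T$ be an algebraic curvature tensor on $\RR^{n}$ with sectional curvatures in $[0,\Lambda]$ and scalar curvature $\tau$. Then
$$
a(-T)^{2}\leq\tfrac43\Lambda\tau\,,\qquad c(T)\leq\tfrac43\Lambda\,,\qquad b(T)^{2}\leq2\Lambda\min\{\Lambda n,\tau\}\,.
$$
\end{prop}

\begin{proof}
Let $h$ be symmetric with eigenvalues $\lambda_{i}$. Let $\sigma_{ij}\in[0,\Lambda]$ be the sectional curvatures of the coordinate planes of an eigenbasis, with $\sigma_{ii}=0$. Then
\begin{equation}\label{e-sym}
|\langle\Phi_{T}h,h\rangle|=\Big|\sum_{i,j}\lambda_{i}\lambda_{j}\sigma_{ij}\Big|\leq|h|^{2}\Big(\sum_{i,j}\sigma_{ij}^{2}\Big)^{1/2}\leq\sqrt{\Lambda\tau}\,|h|^{2}\,.
\end{equation}
Now let $\omega$ be skew-symmetric and $h=(\omega\omega^{t})^{1/2}$, so that $|h|=|\omega|$. The matrix $\left(\begin{smallmatrix}h&\omega\\ \omega^{t}&h\end{smallmatrix}\right)$ is positive semidefinite, hence it is the covariance of a centred Gaussian vector $(x,y)\in\RR^{n}\times\RR^{n}$. The formula for Gaussian fourth moments and \eqref{e-skew} give
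$$
0\leq\mathbb E\,T(x,y,x,y)=T_{ijkl}\big(\omega_{ij}\omega_{kl}+h_{ik}h_{jl}+\omega_{il}\omega_{kj}\big)=3\langle\Phi_{T}\omega,\omega\rangle+\langle\Phi_{T}h,h\rangle\,.
$$
Together with \eqref{e-sym}, this shows that $\lambda_{\max}(\Phi_{-T})\leq\sqrt{\Lambda\tau}$.

Fix unit vectors $v,w$ and let $h^{vw}$ be the symmetric part of $\Phi_{T}(v\otimes w)$, so that $h^{vw}(x,x)=T(x,v,x,w)$. For each unit $x$, the form $T(x,\cdot,x,\cdot)$ is positive semidefinite with norm at most $\Lambda$. Hence $\|h^{vw}\|\leq\Lambda$ and, in an eigenbasis $\{e_{i}\}$ of $h^{vw}$,
$$
|h^{vw}|^{2}=\sum_{i}T(e_{i},v,e_{i},w)^{2}\leq\sum_{i}T(e_{i},v,e_{i},v)\,T(e_{i},w,e_{i},w)\leq\Lambda\,Ric_{T}(w,w)\,.
$$
Let $w$ run through an orthonormal basis. The numbers $|\Phi_{T}(v\otimes w)|^{2}$ add up to $|T_{v}|^{2}$, and by \eqref{e-skew} the skew-symmetric parts contribute $\frac14|T_{v}|^{2}$. Thus $\frac34|T_{v}|^{2}\leq\Lambda\tau$, and the first estimate follows.

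The second estimate is of Berger's type. It follows from the Bianchi identity in the form
$$
3T(x,y,v,w)=2h^{yw}(x,v)-2h^{xw}(y,v)\,.
$$
For the third, use $b(T)\leq\sqrt n\,c(T)$ and $b(T)=b(-T)\leq a(-T)$.
\end{proof}

We decompose the curvature tensor of a metric as
$$
Rm=rI+Z\kn g+W\,,\qquad r=\frac{R}{n(n-1)}\,,\qquad Z=\frac{1}{n-2}\Big(Ric-\frac Rn\,g\Big)\,,
$$
where $W$ is the Weyl tensor. To prove the three theorems at once, we consider numbers $\gamma\in(0,\frac14]$, $\Lambda$ and $\theta$ with
\begin{equation}\label{e-par}
\Lambda\geq1\,,\qquad n\theta\geq1\,,\qquad\Lambda\theta\min\{\Lambda,n\theta\}\leq\gamma^{2}\,,
\end{equation}
and metrics which satisfy, for some $\delta\in(0,1]$,
\begin{equation}\label{e-hyp}
1-\Lambda\leq Sec\leq1\,,\qquad r\geq1-\theta\,,\qquad\mu_{1}+\mu_{2}\geq\delta n\,.
\end{equation}
Note that \eqref{e-par} implies $1/n\leq\theta\leq\Lambda\theta\leq\gamma^{2}$.

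\begin{cor}\label{c-est}
If \eqref{e-par} and \eqref{e-hyp} hold, then at every point
$$
\|Z\|\leq C\,,\quad|Z|\leq C\sqrt{n\theta}\,,\quad a(W)\leq C\gamma n\,,\quad b(W)\leq C\gamma\sqrt{n/\theta}\,,\quad c(Rm)\leq C\gamma^{2}/\theta\,.
$$
\end{cor}

\begin{proof}
The tensor $T=I-Rm$ has sectional curvatures in $[0,\Lambda]$ and scalar curvature $\tau\leq\theta n^{2}$. Since $\mu_{1}\geq-\mu_{2}\geq-(n-1)$, we have $0\leq Ric_{T}\leq2n\,g$. Therefore $|Ric_{T}|^{2}\leq2n\tau\leq2\theta n^{3}$. As $-(n-2)Z$ is the traceless part of $Ric_{T}$, the estimates on $Z$ follow.

Next, $W=-T+U\kn g$, where $U=\frac{1-r}{2}g-Z$ satisfies $\|U\|\leq C$ and $|U|\leq C\sqrt{n\theta}$. By Proposition \ref{p-est} and \eqref{e-kn},
$$
a(W)\leq Cn\sqrt{\Lambda\theta}\,,\qquad b(W)^{2}\leq Cn\Lambda\min\{\Lambda,n\theta\}\,,\qquad c(Rm)\leq C\Lambda\,.
$$
We conclude using \eqref{e-par}.
\end{proof}

\begin{rem}\label{r-pic}
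The isotropic curvature of $X$ on an orthonormal four-frame is
$$
\mathcal I(X)=X_{1313}+X_{1414}+X_{2323}+X_{2424}-2X_{1234}\,.
$$
Consider the curvature operator which is diagonal in the basis $e_{i}\wedge e_{j}$, with eigenvalue $-1$ for $ij=13,14,23,24$ and eigenvalue $1$ otherwise. It has $|Sec|\leq1$, $\tau=16$ and $\mathcal I=-4$. So our hypotheses do not algebraically imply non-negative isotropic curvature.
\end{rem}

\section{Some formulas for the Ricci flow}

We normalize the Ricci flow as $\partial_{t}g=-Ric$. On a closed manifold it exists as long as the curvature stays bounded. In an evolving orthonormal frame one has (see \cite{ham,brebook})
$$
\big(\partial_{t}-\tfrac12\Delta\big)Rm=Q(Rm)\,,\qquad Q(X)_{ijkl}=\tfrac12X_{ijpq}X_{klpq}+X_{ipkq}X_{jplq}-X_{iplq}X_{jpkq}\,.
$$
We write $\Box=\partial_{t}-\frac12\Delta$. The next formulas go back to G. Huisken \cite{hui}. The first is \cite[Lemmas 2.1 and 2.2]{bohmwilk} in our notation, and the other three are its irreducible components.

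\begin{lemma}\label{l-form}
One has
\begin{equation}\label{e-Q}
\begin{split}
Q(Rm)={}&Q(W)+\tfrac{n-2}{2}Z\kn Z+\big((n-2)rZ+\Phi_{W}Z-Z^{2}\big)\kn g\\
&+\big((n-1)r^{2}+|Z|^{2}\big)I\,,
\end{split}
\end{equation}
and $Q(W)$ is totally trace-free. Consequently, along the Ricci flow,
\begin{align*}
\Box r&=(n-1)r^{2}+\tfrac{(n-2)^{2}}{n(n-1)}|Z|^{2}\,,\\
\Box Z&=(n-2)rZ-2\big(Z^{2}-\tfrac1n|Z|^{2}g\big)+\Phi_{W}Z\,,\\
\Box W&=Q(W)+S\,,\qquad S=\tfrac{n-2}{2}Z\kn Z+\big(Z^{2}-\tfrac{1}{2(n-1)}|Z|^{2}g\big)\kn g\,.
\end{align*}
\end{lemma}

We use Hamilton's maximum principle \cite{ham} in the following form.

\begin{lemma}\label{l-max}
Let $Y$ be a smooth tensor field along a Ricci flow on a closed manifold. Let $\mathcal L$ be a compact $O(n)$-invariant set of linear functionals on tensors of the same type. Then $f(t)=\max_{x\in M,\,\ell\in\mathcal L}\ell(Y(x,t))$ is locally Lipschitz. For almost every $t$, and every pair $(x,\ell)$ attaining the maximum, $f'(t)\leq\ell(\Box Y(x,t))$.
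\end{lemma}

\begin{proof}
At an interior time where $f$ is differentiable, $f'=\ell(\partial_{t}Y)$ for every maximizing pair. Extending $\ell$ by parallel transport along the geodesics from $x$ shows that $\ell(\Delta Y)\leq0$.
\end{proof}

All the differential inequalities below hold almost everywhere. Taking maxima over $M$ at time $t$, we set
$$
\alpha(t)=\max a(W)\,,\quad\beta(t)=\max b(W)\,,\quad z(t)=\max|Z|\,,\quad\zeta(t)=\max\|Z\|\,.
$$

\begin{lemma}\label{l-weyl}
Along the Ricci flow on a closed manifold,
$$
\alpha'\leq3\alpha^{2}+Cnz^{2}\,,\qquad\beta'\leq3\alpha\beta+Cnz\zeta\,,\qquad c(Q(W))\leq4\beta^{2}\,.
$$
\end{lemma}

\begin{proof}
Write $\Phi=\Phi_{W}$ and introduce the matrices $(D_{pq})_{ij}=W_{ijpq}$ and $(E_{pq})_{ij}=W_{ipjq}$. The definition of $Q$ gives
$$
\Phi_{Q(W)}h=\Phi^{2}h+\Psi h\,,\qquad\Psi h=\tfrac12\sum_{p,q}D_{pq}hD_{pq}^{t}-\sum_{p,q}E_{pq}h^{t}E_{pq}\,.
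$$
Note that $D_{pq}^{t}=D_{qp}$ and $E_{pq}^{t}=E_{qp}$. For unit vectors $v,w$ we have, using \eqref{e-skew},
\begin{gather}
\sum_{p,q}|D_{pq}v|^{2}=\sum_{p,q}|E_{pq}v|^{2}=|W_{v}|^{2}\leq\alpha^{2}\,,\label{e-row}\\
\sum_{p,q}\langle D_{pq}v,w\rangle^{2}\leq4\beta^{2}\,,\qquad\sum_{p,q}\langle E_{pq}v,w\rangle^{2}\leq\beta^{2}\,.\label{e-entry}
\end{gather}
The bound $c(Q(W))\leq4\beta^{2}$ follows from \eqref{e-entry} and the Cauchy--Schwarz inequality.

We need three more estimates. First, by \eqref{e-row},
\begin{equation}\label{e-q1}
\langle\Psi h,h\rangle=\tfrac12\sum_{p,q}\langle D_{pq}h,hD_{pq}\rangle-\sum_{p,q}\langle E_{pq}h^{t},hE_{pq}^{t}\rangle\leq\tfrac32\alpha^{2}|h|^{2}\,.
\end{equation}
Second, any finite families of vectors $x_{m},y_{m}$ satisfy
$$
\Big|\sum_{m}x_{m}\otimes y_{m}\Big|^{2}\leq\Big(\sum_{m}|x_{m}|^{2}\Big)\max_{|e|=1}\sum_{m}\langle y_{m},e\rangle^{2}\,.
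$$
Hence \eqref{e-row} and \eqref{e-entry} give
\begin{equation}\label{e-q2}
|\Psi(v\otimes w)|=\Big|\tfrac12\sum_{p,q}D_{pq}v\otimes D_{pq}w-\sum_{p,q}E_{pq}w\otimes E_{pq}^{t}v\Big|\leq2\alpha\beta\,.
\end{equation}
Third, consider the matrices $\omega_{j}=W(v,e_{j},\cdot,\cdot)$ and $h_{k}=W(v,\cdot,e_{k},\cdot)$. The last two terms of $Q(W)_{v}$ have the same scalar product with $W_{v}$, by skew-symmetry in $k,l$. Therefore
\begin{equation}\label{e-q3}
\langle Q(W)_{v},W_{v}\rangle=\sum_{j}\langle\Phi\omega_{j},\omega_{j}\rangle+2\sum_{k}\langle\Phi h_{k},h_{k}\rangle\leq3\alpha|W_{v}|^{2}\,.
\end{equation}

Now we apply Lemma \ref{l-max}. By \eqref{e-kn} and $|Z|\leq\sqrt n\|Z\|$, the source term satisfies $a(S)\leq Cnz^{2}$ and $b(S)\leq Cnz\zeta$. It remains to bound the contribution of $Q(W)$, and for this we may assume $\alpha,\beta>0$.

The function $a(X)$ is the maximum of the functionals $\langle\Phi_{X}h,h\rangle$ and $\langle X_{v},\xi\rangle$, with $|h|=|v|=|\xi|=1$. If a maximizing functional is of the first kind, then $\Phi h=\alpha h$, and its value on $Q(W)$ is at most $\frac52\alpha^{2}$ by \eqref{e-q1}. If it is of the second kind, then $W_{v}=\alpha\xi$, and its value on $Q(W)$ is at most $3\alpha^{2}$ by \eqref{e-q3}.

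The function $b(X)$ is the maximum of the functionals $\langle\Phi_{X}(v\otimes w),h\rangle$, with $|v|=|w|=|h|=1$. At a maximum, $\Phi(v\otimes w)=\beta h$. So, by \eqref{e-q2},
$$
\langle\Phi_{Q(W)}(v\otimes w),h\rangle\leq\beta\langle\Phi h,h\rangle+2\alpha\beta\leq3\alpha\beta\,.\qedhere
$$
\end{proof}

The next lemma is a quantitative version of a well-known fact.

\begin{lemma}\label{l-iso}
Let $A$ be a symmetric matrix whose two smallest eigenvalues have sum at least $\sigma>0$. Then $\mathcal I(\frac12A\kn A)\geq\sigma^{2}$ on every orthonormal four-frame.
\end{lemma}

\begin{proof}
One computes
$$
\mathcal I(\tfrac12A\kn A)=(A_{11}+A_{22})(A_{33}+A_{44})-(A_{13}+A_{24})^{2}-(A_{14}-A_{23})^{2}\,.
$$
This is four times the determinant of the Hermitian form induced by $A$ on the complex plane with unitary basis $(e_{1}+ie_{2})/\sqrt2$, $(e_{3}+ie_{4})/\sqrt2$. Every unit vector of that plane has the form $(x+iy)/\sqrt2$ with $x,y$ orthonormal. So both eigenvalues of the form are at least $\sigma/2$.
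\end{proof}

The last ingredient is the classification of manifolds with positive isotropic curvature. Brendle \cite{bre} proved it in the absence of non-trivial incompressible space forms, which covers the simply connected case. Huang \cite{huang} removed that restriction. See \cite{bretsi} for lower dimensions, which we do not need.

\begin{teo}[\cite{bre,huang}]\label{t-pic}
A closed manifold of dimension $n\geq12$ with $\mathcal I(Rm)>0$ on all orthonormal four-frames is standard.
\end{teo}

\section{Proof of Theorems \ref{t-main}, \ref{t-sum} and \ref{t-free}}

The three theorems follow from the next statement.

\begin{prop}\label{p-flow}
For every $\delta\in(0,1]$ there is $\gamma=\gamma(\delta)\in(0,\frac14]$ with the following property. If a closed manifold $(M^{n},g)$ satisfies \eqref{e-par} and \eqref{e-hyp}, then the Ricci flow starting at $g$ has positive isotropic curvature at some time. In particular, $M$ is standard.
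\end{prop}

\begin{proof}
Let
$$
\kappa(t)=\frac{1}{1-(n-1)t}\,,\qquad\kappa'=(n-1)\kappa^{2}\,,
$$
be the curvature of the evolving unit sphere. Put $\kappa_{*}=\gamma/\theta\geq1/\gamma$ and define $t_{*}<1/(n-1)$ by $\kappa(t_{*})=\kappa_{*}$. For $t\in[0,t_{*}]$ we have
\begin{equation}\label{e-time}
nt\leq2\,,\qquad\frac1n\leq\theta\kappa\leq\gamma\,,\qquad\int_{0}^{t}n\kappa^{2}\,ds\leq2\kappa_{*}\,,\qquad\int_{0}^{t}n\theta\kappa^{2}\,ds\leq2\gamma\,.
\end{equation}
Let $[0,t_{1}]\subset[0,t_{*}]$ be an interval on which the flow exists and
\begin{equation}\label{e-boot}
\alpha\leq n\,,\qquad\zeta\leq n\,,\qquad r\leq\kappa+\kappa^{2}/\kappa_{*}\,.
\end{equation}
For small $\gamma$ these inequalities are strict at $t=0$, by Corollary \ref{c-est} and $n\geq\gamma^{-2}$. We first improve them on $[0,t_{1}]$, using Lemmas \ref{l-form} and \ref{l-max} throughout.

\smallskip
\emph{Step 1: the norm of $Z$.} The minimum of $r$ is non-decreasing, so $r>0$. Since $\langle\Phi_{W}Z,Z\rangle\leq\alpha|Z|^{2}$,
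$$
z'\leq\big((n-2)\max r+2\zeta+\alpha\big)z\,,\qquad\text{hence}\qquad\Big(\frac z\kappa\Big)'\leq\Big(\frac{n\kappa^{2}}{\kappa_{*}}+3n\Big)\frac z\kappa\,.
$$
By \eqref{e-time} and Corollary \ref{c-est},
\begin{equation}\label{e-z}
z\leq C\kappa\sqrt{n\theta}\,.
\end{equation}

\emph{Step 2: the scalar curvature.} Let $r_{-}(t)$ and $r_{+}(t)$ be the minimum and the maximum of $r$. From $r_{-}'\geq(n-1)r_{-}^{2}$ and $r_{-}(0)\geq1-\theta$ we get $1/r_{-}\leq1/\kappa+2\theta$. In particular $r\geq\kappa/2$. Then \eqref{e-z} gives
$$
r_{+}'\leq(n-1)r_{+}^{2}+z^{2}\leq(n-1+Cn\theta)\,r_{+}^{2}\,.
$$
Since $r_{+}(0)\leq1$, we obtain $1/r_{+}\geq1/\kappa-C\theta$. As $\theta\kappa\leq\gamma$ is small, it follows that
\begin{equation}\label{e-r}
|r-\kappa|\leq C\theta\kappa^{2}=C\gamma\,\kappa^{2}/\kappa_{*}\,.
\end{equation}

\emph{Step 3: the Weyl tensor.} Lemma \ref{l-weyl} and \eqref{e-z} give $\alpha'\leq3n\alpha+Cn\cdot n\theta\kappa^{2}$. Since $\alpha(0)\leq C\gamma n$, we deduce from \eqref{e-time} that
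\begin{equation}\label{e-a}
\alpha\leq C\gamma n\,.
\end{equation}

\emph{Step 4: the functions $\zeta$ and $\beta$.} Set $u=\zeta/\kappa$ and $q=\beta\sqrt{\theta/n}$, so that $u(0)\leq C$ and $q(0)\leq C\gamma$. Since $\langle\Phi_{W}Z,v\otimes v\rangle=\langle Z,\Phi_{W}(v\otimes v)\rangle$, we have $\|\Phi_{W}Z\|\leq\beta z$. Thus \eqref{e-z}, \eqref{e-r} and $n\theta\kappa\geq1$ give
\begin{equation}\label{e-aux}
\|\Phi_{W}Z\|\leq Cn\kappa q\,,\qquad|(n-2)r-(n-1)\kappa|\leq Cn\theta\kappa^{2}\,.
\end{equation}
The evolution equation of $Z$ now shows that
\begin{equation}\label{e-box}
\|\Box(Z/\kappa)\|\leq\big(Cn\theta\kappa^{2}+2\zeta\big)u+Cnq\,.
\end{equation}
Combining this with Lemma \ref{l-weyl}, \eqref{e-boot} and \eqref{e-z}, we find
$$
u'\leq\big(Cn\theta\kappa^{2}+2n\big)u+Cnq\,,\qquad q'\leq3nq+Cn\theta\kappa^{2}u\,.
$$
By \eqref{e-time}, the coefficients of this system have integrals at most $C$. Gronwall's inequality gives $u+q\leq C$. Inserting $u\leq C$ in the second inequality, and using \eqref{e-time} again, we conclude that
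\begin{equation}\label{e-uq}
q\leq C\gamma\,,\qquad\zeta\leq C\kappa\leq C\gamma n\,.
\end{equation}

For small $\gamma$, the estimates \eqref{e-r}, \eqref{e-a} and \eqref{e-uq} are strictly stronger than \eqref{e-boot}. They also bound the full curvature tensor. By continuity, the flow exists on the whole of $[0,t_{*}]$, and all the estimates above hold there.

\smallskip
\emph{Step 5: the two smallest eigenvalues.} Let $A=g+Z/\kappa$, and let $\sigma(t)$ be the minimum over $M$ of the sum of the two smallest eigenvalues of $A$. Since $(n-2)Z=Ric-(n-1)r\,g$, the hypothesis \eqref{e-hyp} gives
$$
\sigma(0)\geq2+\frac{\delta n-2(n-1)}{n-2}\geq\delta-\frac{2}{n-2}\geq\delta-C\gamma\,.
$$
By \eqref{e-box} and \eqref{e-uq}, $\|\Box A\|\leq C(n\theta\kappa^{2}+\gamma n)$. We apply Lemma \ref{l-max} to the functionals $-A(v,v)-A(w,w)$, with $v,w$ orthonormal, and integrate using \eqref{e-time}. If $\gamma$ is small in terms of $\delta$, we obtain
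\begin{equation}\label{e-sigma}
\sigma\geq\delta-C\gamma\geq\delta/2\qquad\text{on }[0,t_{*}]\,.
\end{equation}

\emph{Step 6: the isotropic curvature.} Formula \eqref{e-Q} can be rewritten as
$$
Q(Rm)=\kappa'\cdot\tfrac12A\kn A+Q(W)+F\,,
$$
where
\begin{align*}
F={}&-\tfrac12Z\kn Z+\Big(\big((n-2)r-(n-1)\kappa\big)Z+\Phi_{W}Z-Z^{2}\Big)\kn g\\
&+\big((n-1)(r^{2}-\kappa^{2})+|Z|^{2}\big)I\,.
\end{align*}
By \eqref{e-kn}, \eqref{e-z}, \eqref{e-r}, \eqref{e-aux} and \eqref{e-uq},
$$
c(F)\leq C\big(\kappa^{2}+n\theta\kappa^{3}+\gamma n\kappa\big)\leq C\gamma\kappa'\,.
$$
By Lemma \ref{l-weyl} and \eqref{e-uq},
$$
c(Q(W))\leq4q^{2}n/\theta\leq C\gamma n\kappa_{*}\,.
$$
Let $\iota(t)$ be the minimum of $\mathcal I(Rm)$ over all points and all orthonormal four-frames. Since $|\mathcal I(X)|\leq6c(X)$, Lemmas \ref{l-max} and \ref{l-iso} and \eqref{e-sigma} yield
$$
\iota'\geq\Big(\frac{\delta^{2}}{4}-C\gamma\Big)\kappa'-C\gamma n\kappa_{*}\,.
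$$
Corollary \ref{c-est} gives $\iota(0)\geq-C\gamma^{2}/\theta=-C\gamma\kappa_{*}$. Integrating, we get
$$
\iota(t_{*})\geq\Big(\frac{\delta^{2}}{4}-C\gamma\Big)(\kappa_{*}-1)-C\gamma\kappa_{*}\,.
$$
Since $\kappa_{*}\geq4$, this is positive when $\gamma$ is a small enough absolute multiple of $\delta^{2}$. Finally $n\geq\gamma^{-2}\geq16$, so $M$ is standard by Theorem \ref{t-pic}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-sum}]
Let $\gamma=\gamma(\delta/4)$ and $\eps=\min\{\delta/16,\gamma^{2}/50\}$. For $n\geq1/\eps$, set $\Lambda=2\eps n$ and $\theta=5/n$. Then \eqref{e-par} holds, because $\Lambda\theta\cdot n\theta=50\eps$. The tensor $T=I-Rm$ has sectional curvatures in $[0,\Lambda]$ and scalar curvature $\tau\leq(4-\delta)n$. In particular $r\geq1-\theta$. In every orthonormal basis,
$$
Ric_{T}(e_{1},e_{1})+Ric_{T}(e_{2},e_{2})\leq\frac\tau2+T_{1212}\leq\Big(2-\frac\delta2+2\eps\Big)n\,.
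$$
Hence $\mu_{1}+\mu_{2}\geq(\frac\delta2-2\eps)n-2\geq\frac\delta4n$, and Proposition \ref{p-flow} applies with $\delta/4$ in place of $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}]
Take $\eps$ from Theorem \ref{t-sum} with $\delta=1$. Since $(n-1)(n-2)>n^{2}-4n$, the manifold $M$ is standard. If $\pi_{1}(M)$ is finite, $M$ is therefore diffeomorphic to a spherical space form.

Suppose that $\pi_{1}(M)$ is infinite. The tensor $T=I-Rm$ has non-negative sectional curvature, so $Ric_{T}\leq\frac\tau2g\leq(n-1)g$. This means that $Ric\geq0$. By the theorem of Cheeger and Gromoll \cite{chegro}, the universal cover splits isometrically as $N^{n-1}\times\RR$. The simply connected factor $N$ has $Sec\leq1$ and scalar curvature at least $(n-1)(n-2)$. Hence it is the unit sphere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-free}]
Let $\gamma=\gamma(\delta)$, $\Lambda=2$, $\theta=\gamma^{2}/4$ and $\eps=\theta^{2}$. If $n\theta\geq1$, then \eqref{e-par} and \eqref{e-hyp} hold, and Proposition \ref{p-flow} applies. If $n\theta<1$, every sectional curvature of $I-Rm$ is at most $\tau/2\leq\eps n^{2}/2<1/2$. Thus $\frac12<Sec\leq1$, and $M$ is diffeomorphic to a spherical space form by the differentiable sphere theorem \cite{bs}.
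\end{proof}

\end{document}
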